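\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\e}{\varepsilon}
\newcommand{\lmin}{\underline{\lambda}}
\newcommand{\lmax}{\overline{\lambda}}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Nikodym sets for self-similar Cantor maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 42B25; Secondary: 28A80, 28A15.}

\begin{abstract}
We show that the maximal operator of the middle-third Cantor measure, dilated about a centre $c$, is unbounded on every $L^p$, $p<\infty$, for all $c$ outside a set of packing dimension zero. In fact, one Lebesgue null set contains almost all of a scaled copy of the Cantor set around every point of the line, so even the density theorem fails. The same is true for almost every centre of every self-similar measure whose Fourier transform does not tend to zero. For many self-similar sets, of dimension arbitrarily close to $1$, the null set contains entire copies. We also prove that the failure is only quasi-logarithmic: the $\delta$-neighbourhood of such a set always has measure at least $\exp(-C(\log\log 1/\delta)^2)$. Whether the maximal operator is bounded for rational centres remains open.
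\end{abstract}

\maketitle

\section{Introduction}

\subsection{Maximal functions associated to Cantor measures}

Given a compactly supported probability measure $\nu$, let
\[
M_\nu f(x)=\sup_{r\in[1,2]}\int |f(x+ry)|\,d\nu(y).
\]
For surface measure on a sphere in $\R^d$, $d\ge2$, this operator is bounded on $L^p$ for large $p$, by the theorems of Stein \cite{Stein} and Bourgain \cite{Bourgain86}. Their results yield a differentiation theorem for spherical averages, and show that a set containing a sphere around every point has positive volume. Aversa and Preiss asked whether sparse subsets of the line can behave in this way. {\L}aba and Pramanik \cite{LP} showed that they can, by constructing random Cantor measures of any dimension larger than $2/3$ with a bounded maximal operator. Shmerkin and Suomala obtained smaller dimensions and better exponents from a variant of fractal percolation.

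\begin{thm}[{\cite[Theorem 1.3]{SS}}]\label{thm:SS}
For each $s\in(1/2,1)$ there is a random Ahlfors $s$-regular Cantor measure $\nu$ such that $M_\nu$ is almost surely bounded on $L^2(\R)$. If $1/(1-s)$ is an even integer, it is bounded on $L^p(\R)$ for all $p>1/s$.
\end{thm}

Both constructions rely on independence between different parts of the Cantor set, and so they exclude the most familiar examples. {\L}aba \cite[\S1]{Laba} lists as open whether self-similar measures differentiate $L^p$ for some finite $p$, and traces the case of the middle-third Cantor measure to Aversa and Preiss in the 1990s. There is also a geometric form of the question: if a set contains a scaled copy of a given Cantor set around every point, must it have positive measure? M\'ath\'e built Cantor sets for which such a set can even have dimension less than $1$, see \cite[Theorem 3.2]{Keleti}. For self-similar sets the question has remained open, see \cite[\S3]{Keleti} and \cite[\S1.2]{Hochman}.

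The known results on self-similar sets all point towards a positive answer. {\L}aba \cite{Laba} proved maximal estimates with an arbitrarily small loss of derivatives for suitable digit sets. Brokering Pinilla, Iosevich and Krause \cite{BIK} proved that missing-digit measures in base $b$ differentiate $L^2$ along the dilations $b^{-k}$ about the origin. Cohen, Shmerkin, Wang and Zakharov \cite[Theorem 1.1]{CSWZ}, building on \cite{OS}, proved Marstrand's projection theorem for Ahlfors regular measures on the set of directions. It follows that a set containing a scaled copy of an Ahlfors regular Cantor set around every point has Hausdorff dimension $1$.

In this article we show that, for self-similar measures without Fourier decay, the answer is as a rule negative. Their maximal operators do not resemble the circular maximal operator. They resemble the planar Nikodym and Kakeya operators, for which null sets exist and the maximal inequality holds with a logarithmic loss \cite{Cordoba}.

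\subsection{Self-similar measures and their centres}\label{subsec:defs}

We write $e(t)=e^{2\pi it}$ and $\widehat\nu(\xi)=\int e(\xi y)\,d\nu(y)$. Lebesgue measure is denoted by $|\cdot|$, and $E(\delta)$ is the $\delta$-neighbourhood of $E$.

A probability measure $\nu$ on $\R$ is \emph{self-similar} if $\nu=\sum_i\pp_i\,\varphi_i\nu$ for finitely many maps $\varphi_i(y)=\lambda_iy+d_i$ with $0<|\lambda_i|<1$, and weights $\pp_i>0$. We impose no separation condition. For a word $w=(w_1,\dots,w_l)$ we write $\varphi_w=\varphi_{w_1}\circ\dots\circ\varphi_{w_l}$, $\varphi_w(y)=\lambda_wy+d_w$ and $\pp_w=\pp_{w_1}\cdots\pp_{w_l}$. Then
\begin{equation}\label{eq:ss}
\nu=\sum_{w\in\W}\pp_w\,\varphi_w\nu,\qquad
\widehat\nu(\xi)=\sum_{w\in\W}\pp_w\,e(d_w\xi)\,\widehat\nu(\lambda_w\xi),
\end{equation}
whenever $\W$ is a finite set of words containing exactly one prefix of each infinite word. The \emph{middle-third Cantor measure} is the law of $\sum_{j\ge1}y_j3^{-j}$, where the $y_j$ are independent and uniform on $\{0,2\}$.

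To dilate $\nu$ one has to choose a centre $c\in\R$. For Borel $f$, put
\[
\A^c_rf(x)=\int f(x+r(y-c))\,d\nu(y),\qquad M^c_\nu f=\sup_{r\in[1,2]}\A^c_r|f|.
\]
Thus $M_\nu^c$ is the maximal operator of a translate of $\nu$. If $\nu$ is self-similar or Ahlfors regular, then so is this translate.

We call $c$ a \emph{Nikodym centre} for $\nu$ if there is a $G_\delta$ set $Y\subset\R$ with $|Y|=0$ such that, for \emph{every} $x\in\R$,
\[
\A^c_r\one_Y(x)=1\quad\text{for a residual set of } r>0.
\]

Finally, the \emph{entropy} of the ternary expansion $c=c_0+\sum_{j\ge1}c_j3^{-j}$ is $\lim_n\frac1n\log_2N_n$, where $N_n$ is the number of distinct blocks $c_{t+1}\dots c_{t+n}$, $t\ge0$.

\subsection{Main results}

\begin{thm}\label{thm:ternary}
If the ternary expansion of $c$ has positive entropy, then $c$ is a Nikodym centre for the middle-third Cantor measure. In particular, this holds for all $c$ outside a set of packing dimension zero.
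\end{thm}

For almost every centre, the only thing that matters is the lack of Fourier decay.

\begin{thm}\label{thm:general}
Let $\nu$ be a self-similar measure on $\R$ such that $\widehat\nu(\xi)\not\to0$ as $\xi\to\infty$. Then Lebesgue almost every $c$ is a Nikodym centre for $\nu$.
\end{thm}

For thinner Cantor sets, the null set can contain whole copies.

\begin{thm}\label{thm:full}
Let $b\ge3$, $D\subset\{0,\dots,b-1\}$ and $K=\{\sum_{j\ge1}y_jb^{-j}:y_j\in D\}$, and assume that $K+K+\Z\neq\R$. If every finite word occurs in the base $b$ expansion of $c$, then there is a Lebesgue null $G_\delta$ set $Y$ such that, for every $x\in\R$,
\[
x+r(K-c)\subset Y\quad\text{for a residual set of }r>0.
\]
\end{thm}

Our last theorem measures the size of the failure. Let
\[
\beta^c_\nu(\delta)=\inf\big\{|E(\delta)|:\ E\text{ Borel},\ M_\nu^c\one_E\ge\tfrac12\text{ on }[0,1]\big\}.
\]
If $M^c_\nu$ were bounded on some $L^p$, $p<\infty$, then $\beta^c_\nu$ would be bounded away from zero.

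\begin{thm}\label{thm:quant}
\begin{enumerate}[\rm(1)]
\item For every non-atomic self-similar measure $\nu$ and every $c\in\R$ there is $C$ such that
\[
\beta^c_\nu(\delta)\ge\exp\big(-C(\log\log1/\delta)^2\big)\qquad(0<\delta<1/100).
\]
\item There is an absolute constant $\alpha_0>0$ such that, for the middle-third Cantor measure and almost every $c$,
\[
\beta^c_\nu(\delta)\le(\log1/\delta)^{-\alpha_0}\qquad\text{for all small }\delta.
\]
\end{enumerate}
\end{thm}

Some comments on these statements and their proofs are in order.

\begin{rem}
Rational centres have zero entropy, and we do not decide whether they are Nikodym centres. In particular, the problem remains open for the middle-third set dilated about its endpoint or its midpoint. For these centres our only contribution is Theorem \ref{thm:quant}(1). Theorem \ref{thm:ternary} does show that a positive solution would have to use the arithmetic of the centre. It cannot follow from properties shared by all translates of $\nu$, such as self-similarity, regularity or the size of $|\widehat\nu|$.
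\end{rem}

\begin{rem}
Theorem \ref{thm:ternary} covers all numbers normal in base $3$, and also $\nu$-almost every point of the Cantor set itself. Theorem \ref{thm:general} covers the Bernoulli convolutions with parameter $\lambda\ne1/2$ and $1/\lambda$ a Pisot number \cite{Erdos}. See \cite{Bremont} for the structure of general self-similar measures without Fourier decay, which we do not use. Theorem \ref{thm:full} applies to the middle-half Cantor set ($b=4$, $D=\{0,3\}$), for which $K+K$ is null. It also applies to $D=\{0,\dots,m\}$ with $2m<b-1$, which gives dimensions arbitrarily close to $1$. It does not apply to the middle-third set, for which $K+K=[0,2]$.
\end{rem}

\begin{rem}
Theorem \ref{thm:quant}(1) is deduced from an $L^p$ estimate, Theorem \ref{thm:Lp}. The estimates of \cite{Laba} and \cite{CSWZ} lose an arbitrarily small power of $\delta$. Ours loses $\exp(C(\log\log1/\delta)^2)$, and by part (2) a loss of $\exp(\alpha_0\log\log1/\delta)$ is unavoidable.
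\end{rem}

\begin{rem}
Testing a maximal inequality on sums of lacunary characters with aligned phases is a classical idea. It underlies Bourgain's entropy criterion \cite{Bourgain88} and the sweeping out constructions of \cite{ABJLRW}; see \cite{CHW} for recent counterexamples at the $L^1$ endpoint. The new point here is that the dilations $1\pm\lambda^v$ preserve the resonances of $\widehat\nu$, while the centre supplies the phases. Our use of the Sauer--Shelah lemma follows Glasner and Weiss \cite{GW}. The weak limits in Section \ref{sec:general} are the generalized characters of \cite{HMP}, and Baire category was applied to related problems in \cite{CCHK}. The cancellation used in Section \ref{sec:upper} is in the spirit of Dolgopyat's method \cite{Dolgopyat}, as applied to fractal measures in \cite{DJ}.
\end{rem}

We record what the theorems say about the questions above. Suppose that $c$ is a Nikodym centre for $\nu$. Given $\e>0$, choose an open set $U\supset Y$ with $|U|<\e$.

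\begin{enumerate}
\item We have $M^c_\nu\one_U\equiv1$. Approximating $\one_U$ from below, we see that no inequality $\|M^c_\nu f\|_q\le C\|f\|_p$ with $p<\infty$ and $0<q\le\infty$ holds, even for continuous $f$ of compact support. So Theorem \ref{thm:SS} does not extend to all Ahlfors regular measures, or even to self-similar ones.
\item We have $\limsup_{r\to0}\A^c_r\one_U(x)=1$ for every $x$. Hence the translate of $\nu$ differentiates no $L^p$ space, including $L^\infty$.
\item By Theorem \ref{thm:full}, there are self-similar Cantor sets of dimension arbitrarily close to $1$ such that a null set contains a scaled copy around every point. Unlike in M\'ath\'e's examples, the null set necessarily has dimension $1$.
\end{enumerate}

\section{Reduction of the main theorems to a finite construction}

It is enough to find sets of small density that work with dilations close to $1$.

\begin{lemma}\label{lem:baire}
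Let $\nu$ be a compactly supported probability measure and $c\in\R$. Suppose that for every $\e\in(0,1)$ there is an open set $U\subset\R$ such that:
\begin{enumerate}[\rm(i)]
\item $|U\cap I|\le\e$ for every interval $I$ of length $1$;
\item for every $x\in\R$ there is $r\in(1-\e,1+\e)$ with $\A^c_r\one_U(x)>1-\e$.
\end{enumerate}
Then $c$ is a Nikodym centre for $\nu$. If {\rm(ii)} holds with the conclusion $x+r(K-c)\subset U$, for a fixed compact set $K$, then the conclusion of Theorem \ref{thm:full} holds for $K$ and $c$.
\end{lemma}

\begin{proof}
Enumerate the positive rationals as $q_1,q_2,\dots$. Let $U_i$ be the set provided for $\e_i=2^{-i}/(2i+q_i)$, and put
\[
Y_k=\bigcup_{i\ge k}q_iU_i,\qquad Y=\bigcap_{k\ge1}Y_k.
\]
By (i), $|q_iU_i\cap[-i,i]|\le\e_i(2i+q_i)=2^{-i}$. Hence $Y$ is a null $G_\delta$ set.

Fix $x$, and let $G_k=\{r>0:\A^c_r\one_{Y_k}(x)>1-1/k\}$. Since $Y_k$ is open, $G_k$ is open by Fatou's lemma. For $i\ge k$, applying (ii) to $U_i$ at the point $x/q_i$ gives an element of $G_k$ within $q_i\e_i\le2^{-i}$ of $q_i$. So $G_k$ is dense. For $r$ in the residual set $\bigcap_kG_k$ we get $\A^c_r\one_Y(x)=\lim_k\A^c_r\one_{Y_k}(x)=1$.

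The last claim follows in the same way, using the sets $\{r>0:x+r(K-c)\subset Y_k\}$, which are open by compactness.
\end{proof}

\section{Proof of Theorems \ref{thm:ternary}, \ref{thm:full} and \ref{thm:quant}(2)}

\subsection{Outline of proof}

The Fourier transform of the middle-third Cantor measure does not decay along the frequencies $3^k$, nor along $3^k\pm3^l$. Dilation by $r=1\pm3^{-v}$ sends a frequency of the first kind to one of the second kind. So the average $\A^c_r$ retains a fixed proportion of the amplitude of $e(3^kx)$, for all large $v\le k$. Its phase, however, depends on $v$ through $3^{k-v}c$.

Now let $\phi$ be an average of $M$ characters $e(3^kx)$. It is small outside a set of measure exponentially small in $M$. If the expansion of $c$ is rich enough, then for each $x$ some choice of $v$ brings the $M$ phases into partial alignment. By the law of large numbers, $\phi$ is then large on most of the corresponding copy of the Cantor set.

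\subsection{Notation and setup}

Until \S\ref{subsec:full}, $\nu$ is the middle-third Cantor measure. We write $\T=\R/\Z$ and
\[
\gamma=|\widehat\nu(1)|=\prod_{j\ge1}|\cos(2\pi3^{-j})|>0.
\]
Let $J_0,J_1\subset\T$ be disjoint closed arcs. We say that a finite set $S\subset\{0,1,2,\dots\}$ is \emph{shattered within time $T$} (by $c$, for these arcs) if for every map $\iota\colon S\to\{0,1\}$ there is an integer $t\in[0,T]$ such that
\[
3^{t+j}c\in J_{\iota(j)}\quad\text{for all }j\in S.
\]
We call $S$ \emph{shattered} if this holds for some $T$. Subsets of shattered sets are shattered.

We use two standard facts. The Sauer--Shelah lemma \cite{Sauer,Shelah} says that if $\mathcal F$ is a family of more than $\sum_{i<k}\binom ni$ subsets of $\{1,\dots,n\}$, then there is a $k$-element set all of whose subsets are traces of members of $\mathcal F$. Hoeffding's inequality \cite{Hoeffding}, applied to real and imaginary parts, says that independent complex random variables with $|Z_j|\le1$ satisfy
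\begin{equation}\label{eq:hoeffding}
\mathbb P\Big(\Big|\frac1M\sum_{j=1}^M(Z_j-\mathbb EZ_j)\Big|\ge h\Big)\le4e^{-Mh^2/4}.
\end{equation}

\subsection{The key lemmas}

\begin{lemma}\label{lem:shatter}
If the ternary expansion of $c$ has positive entropy, then there are disjoint closed arcs $J_0,J_1$ for which $c$ shatters arbitrarily large sets.
\end{lemma}

\begin{lemma}\label{lem:test}
Given disjoint closed arcs $J_0,J_1$, there are an integer $g\ge2$ and $\alpha>0$ with the following property. Suppose that $S$ has $M$ elements, any two at least $g$ apart, and is shattered by $c$ within time $T$. Let $u\ge T+\max S+g$ be an integer. Then there is an open $1$-periodic set $U$ such that:
\begin{enumerate}[\rm(a)]
\item $|U(\delta)\cap[0,1]|\le4e^{-\alpha M}$ for $\delta\le3^{-u-\max S-g}$;
\item for every $x\in\R$ there is $r$ with $|r-1|\le3^{T-u}$ and
\[
\A^c_r\one_U(x)\ge1-4e^{-\alpha M}.
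\]
\end{enumerate}
\end{lemma}

We first deduce the theorems from these lemmas.

\begin{proof}[Proof of Theorem \ref{thm:ternary} (assuming Lemmas \ref{lem:shatter} and \ref{lem:test})]
Take the arcs from Lemma \ref{lem:shatter}, and then $g,\alpha$ from Lemma \ref{lem:test}. Keeping every $g$th element of a large shattered set, we find for each $M$ a shattered set of $M$ elements which are at least $g$ apart. If first $M$ and then $u$ are taken large, the set $U$ satisfies the hypotheses of Lemma \ref{lem:baire}.

For the last claim, fix $\eta>0$. If $c$ has zero entropy, then $N_n\le3^{\eta n}$ for some $n$. So $c$ lies in one of the countably many sets obtained by fixing an integer part, an integer $n$, and a list of at most $3^{\eta n}$ allowed blocks of length $n$. Each of these sets has upper box dimension at most $\eta$. Hence the numbers of zero entropy form a set of packing dimension zero.
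\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}(2) (assuming Lemma \ref{lem:test})]
For a random $c$, the probability that some ternary word of length $k$ is missing from the first $4^k$ disjoint blocks of length $k$ is at most $3^k(1-3^{-k})^{4^k}$. This is summable. So for almost every $c$ and all large $k$, each word of length $k$ equals $c_{t+1}\dots c_{t+k}$ for some $t\le9^k$.

Take $J_0=[0,1/9]$ and $J_1=[1/3,4/9]$, which correspond to the digits $00$ and $10$. For large $M$, the set $S=\{g,2g,\dots,Mg\}$ is then shattered within time $T=9^{Mg+2}$. Given a small $\delta$, let $M$ be the largest integer for which $3^{-3T}\ge\delta$, so that
\[
M\ge\frac{\log\log(1/\delta)}{g\log9}-O(1).
\]
Apply Lemma \ref{lem:test} with $u=2T$, and let $E=\frac32U\cap[-R,R]$, where $R=3+2|c|$. By (b), applied at the point $2x/3$, we have $M^c_\nu\one_E(x)\ge1/2$ for all $x\in[0,1]$. By (a), $|E(\delta)|=O(Re^{-\alpha M})$. So any $\alpha_0<\alpha/(g\log9)$ works.
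\end{proof}

\subsection{Proof of Lemmas \ref{lem:shatter} and \ref{lem:test}}

\begin{proof}[Proof of Lemma \ref{lem:shatter}]
A ternary block is determined by the positions of its $0$'s and of its $1$'s. Hence there are $h>0$ and a digit $\ell\in\{0,1\}$ such that, for infinitely many $n$, the family
\[
\big\{\{j\in\{1,\dots,n\}:c_{t+j}=\ell\}:t\ge0\big\}
\]
has at least $2^{hn}$ members. By the Sauer--Shelah lemma there is $\beta>0$ such that, for infinitely many $n$, there is a set $S'\subset\{1,\dots,n\}$ with $\#S'\ge\beta n$ and the following property: by choosing $t$, we can prescribe freely for which $j\in S'$ we have $c_{t+j}=\ell$.

Split $S'$ into consecutive triples $j<j'<j''$, discarding at most two elements. For large $n$ there are at least $\beta n/4$ triples, and their diameters add up to at most $n$. So at least $\beta n/8$ of them have diameter at most $k=\lceil8/\beta\rceil$.

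For each of these triples we require $c_{t+j'}=\ell$ and $c_{t+j''}\ne\ell$. Then the digits $c_{t+j+1},\dots,c_{t+j+k}$ are neither all $0$ nor all $2$, so $3^{t+j-1}c$ is at distance at least $\rho=3^{-k-1}$ from $\frac13\Z$. It therefore lies in the arc
\[
J_1=\big[\tfrac\ell3+\rho,\tfrac{\ell+1}3-\rho\big]\qquad\text{or}\qquad J_0=\big[\tfrac{\ell+1}3+\rho,\tfrac{\ell+3}3-\rho\big],
\]
according to whether $c_{t+j}=\ell$ or not. These choices are still free. So the numbers $j-1$, with $j$ ranging over the first elements of these triples, form a shattered set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:test}]
Two disjoint closed arcs of the unit circle are strictly separated by a line. So there are $|\omega|=1$, $s\in\R$ and $\sigma\in(0,1]$ such that
\begin{equation}\label{eq:sep}
\re(\omega e(\cdot))\ge s+\sigma\ \text{ on }J_1,\qquad \re(\omega e(\cdot))\le s-\sigma\ \text{ on }J_0.
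\end{equation}
Put $h=\sigma\gamma^2/24$ and $\alpha=h^2/4$, and choose $g\ge2$ with $2\pi3^{-g}\le h$. Define
\[
\phi(z)=\frac1M\sum_{j\in S}e(3^{u+j}z),\qquad U=\{z:|\phi(z)|>3h\}.
\]
If $z$ has ternary digits $z_1,z_2,\dots$, let $e_k(z)=e(\sum_{i=1}^gz_{k+i}3^{-i})$. Then
\begin{equation}\label{eq:trunc}
|e(3^kz)-e_k(z)|\le h\qquad(k\ge0).
\end{equation}

We begin with (a). Since $|\phi'|\le2\pi3^{u+\max S}$, we have $|\phi|>2h$ on $U(\delta)$. By \eqref{eq:trunc}, $|\frac1M\sum_{j\in S}e_{u+j}|>h$ on this set. Under Lebesgue measure on $[0,1]$, the functions $e_{u+j}$, $j\in S$, are independent with mean zero. So (a) follows from \eqref{eq:hoeffding}.

For (b), fix $x$ and put $\theta_j=3^{u+j}(x-c)$. We claim that there are an integer $t\in[0,T]$ and a sign $\varsigma\in\{-1,1\}$ such that the numbers $a_j=e(\theta_j+\varsigma3^{t+j}c)$ satisfy
\begin{equation}\label{eq:align}
\Big|\frac1M\sum_{j\in S}a_j\Big|\ge\frac\sigma2.
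\end{equation}
Indeed, since $|\cos|+|\sin|\ge1$, there is $\zeta\in\{1,i\}$ such that $b_j=\re(\zeta e(\theta_j))$ satisfies $\sum_j|b_j|\ge M/2$. Choose $t_1,t_2\in[0,T]$ so that $3^{t_1+j}c\in J_1$ and $3^{t_2+j}c\in J_0$ when $b_j\ge0$, and the other way round when $b_j<0$. By \eqref{eq:sep},
\[
\sum_{j\in S}b_j\re\big(\omega e(3^{t_1+j}c)\big)-\sum_{j\in S}b_j\re\big(\omega e(3^{t_2+j}c)\big)\ge\sigma M.
\]
Using $2\re z\re z'=\re(zz')+\re(z\overline{z'})$, we bound the left-hand side by half the sum of the four numbers $|\sum_je(\theta_j\pm3^{t_i+j}c)|$, $i=1,2$. One of them is therefore at least $\sigma M/2$, which is \eqref{eq:align}.

Take $r=1-\varsigma3^{t-u}$. Then
\[
\phi(x+r(y-c))=\frac1M\sum_{j\in S}a_j\,e(3^{u+j}y)\,e(3^{t+j}y)^{-\varsigma}.
\]
By \eqref{eq:trunc}, this is within $2h$ of $\frac1M\sum_ja_jZ_j(y)$, where $Z_j=e_{u+j}\,e_{t+j}^{-\varsigma}$. The $2M$ blocks of digits involved are pairwise disjoint, because the elements of $S$ are $g$ apart and $t+\max S+g\le u$. Hence under $\nu$ the $Z_j$ are independent and identically distributed, and their mean $\gamma'$ satisfies
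\[
|\gamma'|=\Big|\int e_0\,d\nu\Big|^2\ge(\gamma-h)^2\ge\gamma^2/2.
\]
By \eqref{eq:align}, the mean of $\frac1M\sum_ja_jZ_j$ has modulus at least $\sigma\gamma^2/4=6h$. By \eqref{eq:hoeffding}, outside a set of $y$ of $\nu$-measure at most $4e^{-\alpha M}$, we have
\[
|\phi(x+r(y-c))|>6h-h-2h=3h.
\]
This proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:full}}\label{subsec:full}

The set $K+K+\Z$ is closed and is not all of $\R$. So for some $g$ there is a closed $b$-adic interval $J$ of length $b^{-g}$ at distance more than $b^{-g}$ from it. Given $M$, choose $T$ so that every word of length $(M+1)g$ occurs in the expansion of $c$ as $c_{t+1}\dots c_{t+(M+1)g}$ with $t\le T$. For an integer $u>T$, let
\[
U=\{z:b^{u+lg}z\notin J+\Z\text{ for }l=1,\dots,M\}.
\]
This set is open and $1$-periodic. Its defining conditions involve disjoint blocks of digits, so $|U\cap[0,1]|=(1-b^{-g})^M$.

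Fix $x$ and put $\theta_l=b^{u+lg}(x-c)$. Choose $t\le T$ so that, for each $l$, the fractional parts of $b^{t+lg}c$ and $\theta_l$ have the same first $g$ digits. With $r=1+b^{t-u}$ and $y\in K$,
\[
b^{u+lg}(x+r(y-c))=(\theta_l-b^{t+lg}c)+b^{u+lg}y+b^{t+lg}y.
\]
The first term is within $b^{-g}$ of an integer, and the other two lie in $K+\Z$. Hence $x+r(K-c)\subset U$. Taking $M$ and then $u$ large, we conclude by Lemma \ref{lem:baire}. \qed

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

\subsection{Outline of proof}

The strategy is that of the previous section, but now we have no explicit resonant frequencies and no independent digits. We obtain substitutes for both from extremality. Self-similarity forces a sequence of frequencies that maximizes $|\widehat\nu|$ in the limit to remain maximizing after multiplication by any $\lambda_w$. The Cauchy--Schwarz inequality then produces many dilations with a common resonant sequence. A second maximization shows that the corresponding characters have almost constant weak limits, and this replaces the law of large numbers.

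\subsection{The key lemmas}

Throughout this section $\nu$ is as in Theorem \ref{thm:general}. We put $\lambda=\lambda_1^2\in(0,1)$ and $r_v=1-\lambda^v$ for integers $v\ge1$.

\begin{lemma}\label{lem:resonant}
There is $\tau\in(0,1]$ with the following property. For all $m\in\N$ and $\eta>0$ there are a set $V$ of $m$ positive integers and a sequence $\xi_n\to\infty$ such that, for each $v\in V$, the functions $y\mapsto e(r_v\xi_ny)$ converge weakly in $L^2(\nu)$ to a function $\chi_v$, and $\gamma_v=\int\chi_v\,d\nu$ satisfies
\[
|\gamma_v|\ge\tau/2,\qquad\|\chi_v-\gamma_v\|_{L^2(\nu)}\le\eta.
\]
\end{lemma}

\begin{lemma}\label{lem:weyl}
Let $\Omega\subset\T^k$ be a finite union of boxes and $\e>0$. There is $Q$ such that, if $t_1\ge Q$ and $t_{i+1}\ge Qt_i$ for $i<k$, then for every interval $I$ of length $1$,
\[
|\{c\in I:(t_1c,\dots,t_kc)\in\Omega\}|\le|\Omega|+\e.
\]
\end{lemma}

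\begin{proof}[Proof of Theorem \ref{thm:general} (assuming Lemmas \ref{lem:resonant} and \ref{lem:weyl})]
Fix $\e\in(0,1)$. We construct a set $U$ that satisfies (i) of Lemma \ref{lem:baire}, and satisfies (ii) for all $c$ outside a set which meets each unit interval in measure at most $\e$. Applying this with $\e=2^{-k}$, $k\ge1$, and using the Borel--Cantelli lemma then proves the theorem.

Choose an integer $M>1000/(\tau^2\e)$, and partition $\T^M$ into $6^M$ cubes of side $1/6$. Let $\Omega\subset(\T^M)^m$ be the set of $m$-tuples of points that miss at least one cube. We take $m$ so large that $|\Omega|\le6^M(1-6^{-M})^m\le\e/2$. Let $Q$ be given by Lemma \ref{lem:weyl} for $\Omega$, with any ordering of its coordinates, and $\e/2$. Choose $g$ with $\lambda^g<\min\{\e,1/Q\}$.

Apply Lemma \ref{lem:resonant} with $mg$ in place of $m$ and with $\eta=M^{-1/2}$, and keep every $g$th element. This gives a set $V$ of $m$ integers, which are at least $g$ and at least $g$ apart. Since $e(r_v\xi_n\,\cdot)-\chi_v\to0$ weakly, we can choose $\zeta_1<\dots<\zeta_M$ inductively from the sequence $(\xi_n)$ so that:
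\begin{enumerate}[\rm(a)]
\item the functions $g_{v,l}=e(r_v\zeta_l\,\cdot)-\chi_v$ satisfy $|\langle g_{v,l},g_{v,l'}\rangle_{L^2(\nu)}|\le1/M$ for all $v\in V$ and $l\ne l'$;
\item $\zeta_{l+1}-\zeta_l\ge M$ for all $l<M$;
\item the $mM$ numbers $\lambda^v\zeta_l$, listed in increasing order, are at least $Q$ and have consecutive ratios at least $Q$.
\end{enumerate}
Define
\[
\phi(z)=\frac1M\sum_{l=1}^Me(\zeta_lz),\qquad U=\{z:|\phi(z)|>\tau/8\}.
\]
By (b), $\int_I|\phi|^2\le2/M$ for each unit interval $I$. Hence $|U\cap I|\le128/(\tau^2M)\le\e$, which is (i).

By (c) and Lemma \ref{lem:weyl}, for all $c$ outside a set that meets each unit interval in measure at most $\e$, the points $(\lambda^v\zeta_lc)_{l\le M}$, $v\in V$, meet every cube. Fix such a $c$, and any $x\in\R$. Choose $v\in V$ so that $(\lambda^v\zeta_lc)_l$ lies in the same cube as $(\zeta_l(c-x))_l$. Then
\[
a_l:=e\big(\zeta_l(x-c)+\lambda^v\zeta_lc\big)\quad\text{satisfies}\quad\re a_l\ge1/2.
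\]
Writing $a=\frac1M\sum_la_l$, we have
\[
\phi(x+r_v(y-c))=\frac1M\sum_{l}a_le(r_v\zeta_ly)=a\gamma_v+a(\chi_v(y)-\gamma_v)+\frac1M\sum_la_lg_{v,l}(y).
\]
The first term on the right has modulus at least $\tau/4$. The second has $L^2(\nu)$ norm at most $M^{-1/2}$. The third has norm at most $(5/M)^{1/2}$, by (a) and because $\|g_{v,l}\|_{L^2(\nu)}\le2$. By Chebyshev's inequality,
\[
\nu\{y:x+r_v(y-c)\notin U\}\le\frac{64(1+\sqrt5)^2}{\tau^2M}<\e.
\]
Since $|r_v-1|<\e$, this is (ii).
\end{proof}

\subsection{Proof of Lemmas \ref{lem:resonant} and \ref{lem:weyl}}

\begin{proof}[Proof of Lemma \ref{lem:resonant}]
Let $\kappa=\limsup_{\xi\to\infty}|\widehat\nu(\xi)|>0$, and define
\[
\kappa_m=\sup_{\#V=m}\ \limsup_{\xi\to\infty}\ \min_{v\in V}|\widehat\nu(r_v\xi)|.
\]
This sequence is non-increasing, and we let $\tau$ be its limit. We first show that $\tau\ge\kappa^2/2$.

Choose $\xi_n\to\infty$ with $|\widehat\nu(\xi_n)|\to\kappa$. By \eqref{eq:ss}, $|\widehat\nu(\xi_n)|$ is at most a weighted average of the numbers $|\widehat\nu(\lambda_w\xi_n)|$, over the words of any fixed length. Each of these has upper limit at most $\kappa$, so each tends to $\kappa$. In particular, $|\widehat\nu(\lambda^a\xi_n)|\to\kappa$ for every integer $a\ge1$.

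Fix $m$ and an integer $H\ge8(m+1)/\kappa^2$. Given $n$, choose $|\omega_a|=1$ with $\omega_a\widehat\nu(\lambda^a\xi_n)\ge0$. By Cauchy--Schwarz, for large $n$,
\[
\frac34\kappa^2H^2\le\Big|\int\sum_{a=1}^H\omega_ae(\lambda^a\xi_ny)\,d\nu(y)\Big|^2\le\sum_{a,a'=1}^H\big|\widehat\nu\big((\lambda^a-\lambda^{a'})\xi_n\big)\big|.
\]
The terms on the right are at most $1$, so at least $\kappa^2H^2/4$ of them are at least $\kappa^2/2$. The sum is symmetric and has $H$ diagonal terms. Hence for some $a$ there are at least $\kappa^2H/8-1/2\ge m$ such terms with $a'>a$. Note that
\[
(\lambda^a-\lambda^{a'})\xi_n=r_{a'-a}\,\lambda^a\xi_n.
\]
The same $a$ and the same $m$ values of $a'$ occur for infinitely many $n$. So $\kappa_m\ge\kappa^2/2$, as claimed.

Now fix $m$ and $\eta$, and let $\eta'=\min\{\tau/2,\eta^2/10\}$. Choose $m_0$ with $\kappa_{m_0}<\tau+\eta'$, and then $m'\ge\max\{2m,m_0/\eta'\}$. Since $\kappa_{m'}\ge\tau$, there are a set $V'$ of $m'$ positive integers and a new sequence $\xi_n\to\infty$ such that $|\widehat\nu(r_v\xi_n)|\ge\tau-\eta'$ for all $v\in V'$ and all $n$. After passing to a subsequence, the weak limits $\chi_v$ exist, and $|\gamma_v|\ge\tau-\eta'\ge\tau/2$.

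Let $\Pi$ be the coding map from the space of infinite words to $\R$. It sends the Bernoulli measure with weights $(\pp_i)$ to $\nu$. The mean of $e(\xi\,\Pi(\cdot))$ over the cylinder $[w]$ is $e(d_w\xi)\widehat\nu(\lambda_w\xi)$. So the mean $\gamma_{v,w}$ of $\chi_v\circ\Pi$ over $[w]$ satisfies
\[
|\gamma_{v,w}|=\lim_{n\to\infty}\big|\widehat\nu(r_v|\lambda_w|\xi_n)\big|.
\]
By the choice of $m_0$, for each $w$ fewer than $m_0$ elements $v\in V'$ have $|\gamma_{v,w}|\ge\tau+\eta'$. Therefore
\[
\frac1{m'}\sum_{v\in V'}|\gamma_{v,w}|^2\le(\tau+\eta')^2+\eta'.
\]
Multiply by $\pp_w$, sum over all words of length $l$, and let $l\to\infty$. By martingale convergence, the same bound holds for $\frac1{m'}\sum_v\|\chi_v\|^2_{L^2(\nu)}$. Subtracting $|\gamma_v|^2\ge(\tau-\eta')^2$ gives
\[
\frac1{m'}\sum_{v\in V'}\|\chi_v-\gamma_v\|^2_{L^2(\nu)}\le5\eta'\le\frac{\eta^2}2.
\]
So at least $m'/2\ge m$ elements $v\in V'$ satisfy $\|\chi_v-\gamma_v\|_{L^2(\nu)}\le\eta$.
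\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weyl}]
Majorize $\one_\Omega$ by a trigonometric polynomial with mean at most $|\Omega|+\e/2$. If $Q$ is large, then each of its non-zero frequencies $h\in\Z^k$ satisfies $|\sum_ih_it_i|\ge Q/2$. So the non-constant terms contribute $O(1/Q)$ to the integral over $c\in I$.
\end{proof}

\section{Proof of Theorem \ref{thm:quant}(1)}\label{sec:upper}

We say that $f$ \emph{has frequencies in} $S$ if $f(x)=\int e(\xi x)h(\xi)\,d\xi$ for some $h\in C_c^\infty(\R)$ supported in $S$. We will prove the following estimate.

\begin{thm}\label{thm:Lp}
Let $\nu$ be a non-atomic self-similar measure and $c\in\R$. There is $C$ such that, if $N\ge100$, $C\log\log N\le p<\infty$, and $f$ has frequencies in $[-N,N]$, then
\[
\Big\|\sup_{r\in[1,2]}|\A^c_rf|\Big\|_p\le C(\log N)^2\|f\|_p.
\]
\end{thm}

Fix $\psi\ge0$ with frequencies in $[-1,1]$ such that $\psi\ge1$ on $[-2,2]$. To deduce Theorem \ref{thm:quant}(1), we may assume that the set $E$ is bounded. The function $f=\one_{E(\delta)}*\delta^{-1}\psi(\cdot/\delta)$ has frequencies in $[-1/\delta,1/\delta]$, and satisfies $f\ge\one_E$ and $\|f\|_p\le\|\psi\|_1|E(\delta)|^{1/p}$. If $M^c_\nu\one_E\ge1/2$ on $[0,1]$, then Theorem \ref{thm:Lp} with $p=C\log\log(1/\delta)$ gives
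\[
1\le\big(2C\|\psi\|_1\log^2(1/\delta)\big)^p\,|E(\delta)|,
\]
which is the required bound.

\subsection{Outline of proof}

After splitting $f$ into narrow frequency bands, we build up the average over $\nu$ one generation at a time. At each stage we keep track of the $\ell^p$ norm of its values over separated sets of points $(x,r)$. Every generation refines the resolution in $r$, and so it could multiply the number of large values by a constant. But two nearby dilations cannot both be in phase. The smaller of the two values therefore loses a fixed factor, and the loss per generation is only $1+O(\rho^p)$, with $\rho<1$. There are $O(\log N)$ generations, which explains the range of $p$.

\subsection{Notation and setup}

Translates of self-similar measures are self-similar, so we assume that $c=0$. Constants may depend on $\nu$, but never on $p$, $N$, $t$ or $f$. Choose $B\ge1$ so that each $\varphi_i$ maps $[-B,B]$ into itself. Then $\nu$ is supported on $[-B,B]$, and $|d_w|\le B$ for all $w$. Let $\lmin=\min_i|\lambda_i|$ and $\lmax=\max_i|\lambda_i|$.

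A finite set $W\subset\R^2$ is \emph{$(X,s)$-separated} if any two distinct points $(x,r),(x',r')\in W$ satisfy $|x-x'|\ge X$ or $|r-r'|\ge s$. For a function $G$ on $\R^2$, let
\[
\|G\|_{X,s}=\sup\Big\{\Big(\sum_{P\in W}|G(P)|^p\Big)^{1/p}:W\text{ is }(X,s)\text{-separated}\Big\}.
\]
We need three simple facts.

First, suppose that a finite family of points $P_k$, possibly with repetitions, has at most $m$ members in each box of size $X\times s$. Tile the plane by such boxes, and colour them periodically with four colours. This splits the family into $4m$ separated sets, so
\begin{equation}\label{eq:mult}
\sum_k|G(P_k)|^p\le4m\|G\|_{X,s}^p.
\end{equation}

Second, the norm $\|\cdot\|_{X,s}$ is translation invariant. If $G$ is bounded, with spectrum in $[-a,a]\times[-a',a']$, then its partial derivatives are convolutions of $G$ in one variable with kernels of $L^1$ norm $O(a)$ and $O(a')$. Hence, with an absolute constant $C_0$,
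\begin{equation}\label{eq:bernstein}
\|\partial_xG\|_{X,s}\le C_0a\|G\|_{X,s},\qquad\|\partial_rG\|_{X,s}\le C_0a'\|G\|_{X,s}.
\end{equation}

Third, if $f$ has frequencies in $[-2,2]$, then $f=f*k$ for a fixed Schwartz function $k$. By Young's inequality,
\begin{equation}\label{eq:PP}
\Big\|\sup_{|h|\le2B}|f(\cdot+h)|\Big\|_p\le C\|f\|_p,\qquad\sum_{j\in\Z}\sup_{[j,j+1]}|f|^p\le C^p\|f\|_p^p.
\end{equation}

For $|t|\ge1$ we define
\[
X(t)=1+\frac{B\log|t|}{\lmin\log(1/\lmax)},\qquad F_t(x,r)=\psi(r)\int f(x+rty)\,d\nu(y),
\]
and
\[
\Phi(t)=\|F_t\|^p_{X(t),1/|t|}.
\]
The function $X$ is chosen so that
\begin{equation}\label{eq:X}
X(t)-X(t\lambda_i)\ge B/\lmin\qquad\text{whenever }|t\lambda_i|\ge1.
\end{equation}

\subsection{The key lemma}

\begin{lemma}\label{lem:step}
There are $\e,\rho\in(0,1)$ and $C_1$, depending only on $\nu$, with the following property. Let $p\ge2$, and let $f$ have frequencies in $[1-\e/X(N),1+\e/X(N)]$. If $t_0:=(\lmin\e)^{-1}\le|t|\le N$, then
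\[
\Phi(t)\le(1+C_1\rho^p)\sup\{\Phi(t'):1\le|t'|\le\lmax|t|\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:Lp} (assuming Lemma \ref{lem:step})]
Let $f$ first be as in the lemma. Suppose that $1\le|t|\le t_0$ and that $W$ is $(X(t),1/|t|)$-separated. For each $y\in[-B,B]$ and $j,k\in\Z$, only $O(1)$ points of $W$ satisfy $r\in[k,k+1]$ and $x+rty\in[j,j+1]$. By Jensen's inequality and \eqref{eq:PP}, applied to both $f$ and $\psi$, we get $\Phi(t)\le C^p\|f\|_p^p$.

Iterating Lemma \ref{lem:step} at most $O(\log N)$ times, we obtain
\[
\Phi(t)\le(1+C_1\rho^p)^{C\log N}C^p\|f\|_p^p\qquad(1\le t\le N).
\]
If $p$ is at least a large multiple of $\log\log N$, then $\rho^p\le1/\log N$, so the first factor is bounded. Split $\R$ into intervals of length $X(N)$, and treat the even and odd intervals separately. This gives
\[
\int\sup_{r\in[1,2]}|F_t(x,r)|^p\,dx\le2X(N)\Phi(t).
\]
Also $X(N)^{1/p}=O(1)$. After rescaling by $t$, we conclude that
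\begin{equation}\label{eq:band}
\Big\|\sup_{r\in[1,2]}|\A^0_rf|\Big\|_p\le C\|f\|_p
\end{equation}
whenever $f$ has frequencies in $t\cdot[1-\e/X(N),1+\e/X(N)]$ for some $1\le t\le N$. By complex conjugation, the same holds for the reflected intervals.

For general $f$, we may double $N$ and assume that the frequencies lie in $[-N/2,N/2]$. Let $a=\e/(2X(N))$, and choose $\eta\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\eta(\cdot-k)=1$. Apply to $f$ the Fourier multipliers $\eta(a^{-1}\log(\pm\xi)-k)$, $k\ge0$, each supported on one half-line. After affine changes of variable they form a bounded family in $C^\infty_c$, so their kernels have bounded $L^1$ norms. Only $O((\log N)^2)$ of the resulting pieces are non-zero, and \eqref{eq:band} applies to each of them with $t=e^{ka}$. What remains of $f$ has frequencies in $[-1,1]$ and $L^p$ norm $O((\log N)^2\|f\|_p)$, so it is handled by \eqref{eq:PP}.
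\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}

Since $\nu$ has no atoms, it is not carried by an arithmetic progression. Hence
\[
\kappa_0:=\sup\{|\widehat\nu(\theta)|:1\le|\theta|\le1/\lmin\}<1.
\]
Put $\kappa_1=(1+\kappa_0)/2$ and $\rho_0=\sqrt{(1+\kappa_1)/2}<1$. Let $C_2=C_0(2+3B/\lmin)$, and choose $\e\in(0,1)$ so small that
\begin{equation}\label{eq:eps}
\kappa_0+2\pi B\e/\lmin\le\kappa_1,\qquad\rho:=\rho_0+C_2\e<1.
\end{equation}
Fix $t$, and denote the supremum in the lemma by $\Psi$. For a word $w$, let $\sigma_w(x,r)=(x+rtd_w,r)$. By \eqref{eq:ss},
\begin{equation}\label{eq:rec}
F_t=\sum_{w\in\W}\pp_w\,F_{t\lambda_w}\circ\sigma_w.
\end{equation}

Let $W$ be $(X(t),1/|t|)$-separated. Call two distinct points of $W$ \emph{close} if $|x-x'|<X(t)$ and $|r-r'|<(\lmin|t|)^{-1}$. Go through $W$ in decreasing order of $|F_t|$, and keep a point if it is not close to any point kept earlier. This splits $W$ into the kept points $W_0$ and the rest $W_1$. No two points of $W_0$ are close. Each $P'\in W_1$ has a close partner $P\in W_0$ with $|F_t(P')|\le|F_t(P)|$. We estimate the two parts separately.

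\emph{The kept points.} For each letter $i$, the set $\sigma_iW_0$ is $(X(t\lambda_i),1/|t\lambda_i|)$-separated. Indeed, if two points of $W_0$ satisfy $|r-r'|<1/|t\lambda_i|$, then $|x-x'|\ge X(t)$, because they are not close. The map $\sigma_i$ changes $x-x'$ by at most $B/\lmin$, and we may apply \eqref{eq:X}. By \eqref{eq:rec} for words of length one, and Jensen's inequality,
\begin{equation}\label{eq:kept}
\sum_{P\in W_0}|F_t(P)|^p\le\sum_i\pp_i\Phi(t\lambda_i)\le\Psi.
\end{equation}

\emph{The remaining points.} Let $\W$ be the set of words $w$ with $|\lambda_w|\le\e$ and no proper prefix with this property. Then $\lmin\e<|\lambda_w|\le\e$, and $1\le|t\lambda_w|\le\lmax|t|$. Put
\[
G_w(x,r)=e(-x)F_{t\lambda_w}(x,r).
\]
This function is bounded and has the same modulus as $F_{t\lambda_w}$. Its spectrum lies in $[-a,a]\times[-a',a']$, where $a=\e/X(N)$ and $a'=3B\e|t|$.

Let $P'=(x',r')\in W_1$ have partner $P=(x,r)$, and put $\theta=(r-r')t$. The two points are close and $W$ is separated, so $1\le|\theta|\le1/\lmin$. Define
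\[
h_w=e(r'td_w)\,G_w(\sigma_wP'),\qquad E_w=|G_w(\sigma_wP)-G_w(\sigma_wP')|.
\]
By \eqref{eq:rec},
\[
|F_t(P')|=\Big|\sum_w\pp_wh_w\Big|,\qquad|F_t(P)|\le\Big|\sum_w\pp_we(\theta d_w)h_w\Big|+\sum_w\pp_wE_w.
\]
The two sums containing $h_w$ are inner products of $(h_w)$ with unit vectors in $L^2(\W,\pp)$. Since $|\widehat\nu(\lambda_w\theta)-1|\le2\pi B\e/\lmin$, it follows from \eqref{eq:ss} and \eqref{eq:eps} that these unit vectors have inner product of modulus
\[
\Big|\sum_w\pp_we(\theta d_w)\Big|\le|\widehat\nu(\theta)|+2\pi B\e/\lmin\le\kappa_1.
\]
Their Gram matrix thus has norm at most $1+\kappa_1$. So the squared moduli of the two sums add up to at most $(1+\kappa_1)\sum_w\pp_w|h_w|^2$, and the smaller of the two has modulus at most $\rho_0(\sum_w\pp_w|h_w|^2)^{1/2}$. As $|F_t(P')|\le|F_t(P)|$ and $p\ge2$, we conclude that
\begin{equation}\label{eq:pointwise}
|F_t(P')|\le\rho_0\Big(\sum_w\pp_w|G_w(\sigma_wP')|^p\Big)^{1/p}+\sum_w\pp_wE_w.
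\end{equation}

It remains to sum this over $P'$. For $s\in[0,1]$, let $P_{w,s}=\sigma_w((1-s)P'+sP)$. By \eqref{eq:X}, the coordinates of $\sigma_wP-\sigma_wP'$ are bounded in absolute value by $X(t)+B/\lmin\le2X(N)$ and $(\lmin|t|)^{-1}$. Hence
\begin{equation}\label{eq:error}
E_w\le\int_0^1\Big(2X(N)\,|\partial_xG_w(P_{w,s})|+\frac{|\partial_rG_w(P_{w,s})|}{\lmin|t|}\Big)\,ds.
\end{equation}
Fix $w$, $s$ and a box of size $X(t\lambda_w)\times|t\lambda_w|^{-1}$. The points $P'$ for which $P_{w,s}$ lies in this box are contained in a box of size
\[
\Big(3X(t)+\frac B{\lmin\e}\Big)\times\frac3{\lmin\e|t|}.
\]
Since $W$ is separated and $X(t)\ge1$, there are at most $m$ of them, where $m$ depends only on $B$, $\lmin$ and $\e$. Thus \eqref{eq:mult} applies to each family $(P_{w,s})_{P'\in W_1}$. The case $s=0$ gives
\[
\sum_{P'\in W_1}|G_w(\sigma_wP')|^p\le4m\Psi.
\]
Using also \eqref{eq:error}, \eqref{eq:bernstein} and Minkowski's inequality, we get
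\[
\Big(\sum_{P'\in W_1}E_w^p\Big)^{1/p}\le C_0\Big(2X(N)a+\frac{a'}{\lmin|t|}\Big)(4m\Psi)^{1/p}=C_2\e\,(4m\Psi)^{1/p}.
\]
Inserting these two bounds in \eqref{eq:pointwise} yields
\[
\sum_{P'\in W_1}|F_t(P')|^p\le4m(\rho_0+C_2\e)^p\Psi=4m\rho^p\Psi.
\]
Together with \eqref{eq:kept}, this proves the lemma with $C_1=4m$. \qed

\end{document}
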